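\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bS{\mathbb{S}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cJ{\mathcal{J}}
\def\fm{\mathfrak{m}}
\def\1{\mathbf 1}
\def\e{\varepsilon}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cp}{Cap}

\begin{document}

\title[Dimension-free hitting probabilities]{A maximal inequality for Gaussian
random fields, dimension-free hitting probabilities and collision of
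eigenvalues of large random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G15, 60G60, 60J45, 60G42, 60B20}
\keywords{Gaussian random fields, maximal inequality, hitting probabilities,
capacity, second quantization, fractional Brownian motion, eigenvalues}

\begin{abstract}
Let $X$ be a Gaussian random field with $d\le\infty$ components. We prove that
the non-nested conditional expectations $\E[Z\,|\,X(t)]$ satisfy Doob's maximal
inequality in $L^p$, $p>1$, whenever $\sigma(X(t))$ is the intersection of
finitely many Gaussian filtrations that meet at a uniformly positive angle. No
Markov or commutation property is required. It follows that the probability
that the graph of $X$ meets an arbitrary Borel set is comparable to a capacity,
with constants independent of $d$. This applies to multiparameter fractional
Brownian motions, fractional Brownian sheets and linear stochastic heat
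equations. For $n\times n$ random matrices with such entries, we determine the
probability that $k$ eigenvalues ever come within distance $\e$ of each other,
up to constants independent of both $n$ and $\e$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How close can the eigenvalues of a large random matrix come to each other when
its entries are Gaussian random fields? For Brownian entries the eigenvalues
form Dyson's Brownian motion \cite{Dyson} and never collide. For more general
entries, Jaramillo and Nualart \cite{JN} and Song, Xiao and Yuan \cite{SXY}
treated a collision as a visit of a Gaussian field to a set of degenerate
matrices. Suppose that the entries have H\"older exponents $H_1,\dots,H_N$, put
$Q=\sum_j1/H_j$, and let $q$ be the codimension of the set of matrices with a
$k$-fold eigenvalue. Then $k$ eigenvalues collide with positive probability if
$Q>q$, and do not collide if $Q<q$. Lee, Song, Xiao and Yuan \cite{LSXY}
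excluded collisions in the critical case $Q=q$, by proving that a set is polar
when its neighborhoods have small enough volume. These results are qualitative
and concern a fixed matrix size $n$. A quantitative answer needs hitting
estimates that are sharp in the critical case and uniform in the dimension
$d\asymp n^2$ of the state space.

For Markov processes such estimates are classical. Kakutani \cite{Kakutani}
characterized the polar sets of Brownian motion by capacity. Benjamini, Pemantle
and Peres \cite{BPP} showed that Martin capacity gives its hitting probabilities
up to a factor $2$ in every dimension $d\ge3$, and Fukushima \cite{Fukushima}
treated the Ornstein--Uhlenbeck process on Wiener space. The theory extends to
fields with a multiparameter Markov property, where Cairoli's inequality
\cite{Cairoli} for commuting filtrations is available
\cite{FS,Bauer,HS,KS,DN}. In particular, Khoshnevisan and Shi \cite{KS} found
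the polar sets of the Brownian sheet, and Lee and Xiao \cite{LX} allowed an
arbitrary compact set of times. For fractional Brownian motion and other
non-Markov fields, the general estimates bound the hitting probability from
below by a capacity but from above only by a Hausdorff measure
\cite{Xiao99,BLX,Xiao09}, with constants depending on $d$. Even for fixed $d$,
the characterization of polar sets of such fields is recorded as open in the
recent paper of Hakiki, Lee and Xiao \cite{HLX}.

We show that for Gaussian fields the Markov property can be replaced by an angle
condition. With one parameter, the condition says that, given the present, the
maximal correlation between past and future is bounded away from $1$. (The
Markov property says that it is $0$.) Our main result, Theorem \ref{Th:max},
gives under this condition
\[
\Big\|\sup_t\big|\E[Z\,|\,X(t)]\big|\Big\|_p\le C_p\|Z\|_p,\qquad p>1,
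\]
for every random variable $Z$, with $C_p$ independent of $d$. It has three
consequences.
\begin{itemize}
\item The probability that the graph of $X$ meets any Borel space-time set is
comparable to the capacity of that set, uniformly in $d\le\infty$ (Theorem
\ref{Th:cap}).
\item For sets not depending on time, this capacity is comparable to the
Gaussian $(Q/2,2)$-capacity of Malliavin calculus, again uniformly in
$d\le\infty$ (Theorem \ref{Th:Q}). For fixed finite $d$ one obtains Kakutani's
criterion (Corollary \ref{Co:Riesz}).
\item The probability of a near-collision of $k$ eigenvalues is determined up to
constants, uniformly in $n$ (Theorem \ref{Th:matrix}). In the critical case of
\cite{LSXY}, they come within distance $\e$ with probability of order
$\min\{1,\,n^{1+q/2}/\log(e/\e)\}$.
\end{itemize}

The method differs from the random coverings of
\cite{Talagrand95,Talagrand98,DMX,LSXY,HLX}, whose volume estimates depend on
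$d$. We work with operators on the underlying Gaussian Hilbert space. We write
the projection onto the span of $X(t)$ \emph{exactly} as a finite product of
three kinds of contractions: constant ones, projections belonging to
filtrations, and one correction of small norm. After second quantization every
factor is a positive operator, so their maximal inequalities can be composed.
Doob's inequality handles the filtrations, and hypercontractivity handles the
correction. The tools themselves are known. Composing maximal inequalities is
Cairoli's argument, approximating an intersection by iterated projections goes
back to von Neumann, and the entropy bound is Pisier's (see
\cite[Chapter 11]{LT}). Realizing a linear combination of contractions as a
corner of their direct sum is a standard dilation, used for example in
\cite{CW}.

Section \ref{sec:hit} contains the maximal inequality and the hitting estimates.
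In Section \ref{sec:ex} we check the assumptions for the main examples. Section
\ref{sec:rm} treats random matrices.

\section{Hitting probabilities in arbitrary dimension}\label{sec:hit}

Let $I\subset\R^N$ be a compact interval with nonempty interior. Let
$X_0=\{X_0(t),t\in I\}$ be a real centered continuous Gaussian field with
variance $\sigma(t)^2>0$ and correlation function $\rho(s,t)$. For
$d\in\mathbb N\cup\{\infty\}$, let $X$ be the $\R^d$-valued field whose
components are independent copies of $X_0$, defined on a complete probability
space. The space $\R^\infty$ carries the product topology. We put
$\bar X(t)=X(t)/\sigma(t)$; its law is the standard Gaussian measure $\gamma$ on
$\R^d$.

A \emph{Gaussian space} is a separable closed subspace of $L^2(\bP)$ consisting
of centered Gaussian variables. Conditioning on a subspace means conditioning on
the $\sigma$-field it generates.

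\begin{definition}\label{Def:trans}
A family $(\cH_t)_{t\in T}$ of closed subspaces of a Gaussian space $\cH$ is
\emph{$(J,\Lambda)$-transversal} if there are closed subspaces
$\cH_t\subset\cH_t^j\subset\cH$, $1\le j\le J$, such that for each $j$ the spaces
$\cH^j_t$, $t\in T$, are totally ordered by inclusion, and
\begin{equation}\label{e:trans}
\Var(Y\,|\,\cH_t)\le\Lambda\sum_{j=1}^J\Var(Y\,|\,\cH^j_t)
\qquad\text{for all }Y\in\cH,\ t\in T.
\end{equation}
\end{definition}

Condition \eqref{e:trans} says that the spaces $\cH^j_t$ intersect in $\cH_t$ at
an angle bounded below. If they intersect in $\cH_t$ and their projections
commute, as in Cairoli's setting, it holds with $\Lambda=1$. We use two
assumptions on $X_0$.
\begin{enumerate}
\item[{\bf(A1)}] $I$ is a finite union of sets $T$ for which the lines
$\R X_0(t)$, $t\in T$, form a transversal family in some Gaussian space.
\item[{\bf(A2)}] There are $H_1,\dots,H_N\in(0,1)$ and $c,C>0$ such that, with
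$\Delta(s,t)=\sum_j|s_j-t_j|^{H_j}$,
\[
c\Delta(s,t)^2\le\Var(X_0(s)\,|\,X_0(t))\le\E(X_0(s)-X_0(t))^2\le C\Delta(s,t)^2,
\qquad s,t\in I.
\]
\end{enumerate}
Under {\bf(A2)} we put $Q=\sum_j1/H_j$. Except in Corollary \ref{Co:Riesz} and
its proof, constants, including those implicit in $\asymp$, never depend on $d$.

We next define the capacities. For $|r|<1$ and finite $m\le d$, the Mehler kernel
in the first $m$ coordinates is
\[
\Phi^m_r(x,y)=\prod_{i=1}^m\frac1{\sqrt{1-r^2}}
\exp\Big(\frac{2rx_iy_i-r^2x_i^2-r^2y_i^2}{2(1-r^2)}\Big).
\]
For a finite measure $\mu$ on $I\times\R^d$ and a Borel set
$G\subset I\times\R^d$, put
\[
\cE(\mu)=\sup_{m,\ 0<r<1}\iint\Phi^m_{r\rho(s,t)}(x,y)\,\mu(ds,dx)\,\mu(dt,dy),
\qquad \Cp(G)=\sup_\mu\frac1{\cE(\mu)},
\]
where the last supremum is over probability measures carried by $G$. When
$d<\infty$ and $|\rho(s,t)|<1$, the kernel $\Phi^d_{\rho(s,t)}$ is the density
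of $(\bar X(s),\bar X(t))$ with respect to $\gamma\otimes\gamma$. So $\cE$ is
the energy of the second moment method, regularized by $m$ and $r$.

For a finite measure $\nu$ on $\R^d$ and a Borel set $F\subset\R^d$, put
\begin{gather*}
e_\nu(u)=\sup_m\iint\Phi^m_{e^{-u}}\,d\nu\,d\nu,\qquad
\cE_Q(\nu)=\int_0^\infty u^{Q/2-1}e^{-u}e_\nu(u)\,du,\\
\Cp_Q(F)=\sup\{1/\cE_Q(\nu):\ \nu\text{ a probability measure carried by }F\}.
\end{gather*}
Let $P_u=e^{uL}$ be the Ornstein--Uhlenbeck semigroup on $L^2(\gamma)$. It is
contractive, so $e_\nu$ is nonincreasing. If $\nu=h\gamma$ with
$h\in L^2(\gamma)$, then $e_\nu(u)=\|P_{u/2}h\|_2^2$, and $\cE_Q(\nu)$ is a
constant multiple of $\|(1-L)^{-Q/4}h\|_2^2$. Thus $\Cp_Q$ is, up to a constant
factor, the $(Q/2,2)$-capacity of Malliavin calculus in its energy form
\cite{Sugita}.

Our main result is the following.

\begin{theorem}\label{Th:max}
Let $1<p<\infty$ and let $(\cH_t)_{t\in T}$ be a countable
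$(J,\Lambda)$-transversal family. There is a constant $C$, depending only on
$p$, $J$ and $\Lambda$, such that
\[
\Big\|\sup_{t\in T}\big|\E[Z\,|\,\cH_t]\big|\Big\|_p\le C\|Z\|_p
\qquad\text{for all }Z\in L^p(\bP).
\]
\end{theorem}

It implies that the second moment method is sharp for every target.

\begin{theorem}\label{Th:cap}
Assume {\bf(A1)}. There is a constant $C$, depending only on the law of $X_0$,
such that for all $d\le\infty$ and all Borel sets $G\subset I\times\R^d$,
\[
\Cp(G)\le\bP\big((t,\bar X(t))\in G\text{ for some }t\in I\big)\le C\Cp(G).
\]
\end{theorem}

Since $G$ is arbitrary, this covers the event $(X+f)(E)\cap F\ne\emptyset$ for
all Borel sets $E$, $F$ and every Borel drift $f$. For targets that do not depend
on time, only the number $Q$ matters.

\begin{theorem}\label{Th:Q}
Assume {\bf(A1)} and {\bf(A2)}. There is a constant $C$, depending only on the
law of $X_0$, such that for all $d\le\infty$:
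\begin{itemize}
\item[(i)] for every Borel set $F\subset\R^d$,
\[C^{-1}\Cp_Q(F)\le\bP(\bar X(I)\cap F\ne\emptyset)\le C\Cp_Q(F);\]
\item[(ii)] for every countable $T\subset I$ and every $f$ in the domain of
$(1-L)^{Q/4}$,
\[\big\|\sup\nolimits_{t\in T}|f(\bar X(t))|\big\|_2
\le C\|(1-L)^{Q/4}f\|_{L^2(\gamma)}.\]
\end{itemize}
\end{theorem}

Let $K_a(r)$ equal $r^{-a}$, $\log(e/\min\{r,1\})$ or $1$ according as $a>0$,
$a=0$ or $a<0$. Let $\mathcal C_a$ be the Bessel--Riesz capacity, which has
kernel $K_a(|x-y|)$.

\begin{corollary}\label{Co:Riesz}
Assume {\bf(A1)} and {\bf(A2)}, and let $d,R<\infty$. For Borel sets
$F\subset\{|x|\le R\}$ we have
$\bP(X(I)\cap F\ne\emptyset)\asymp\mathcal C_{d-Q}(F)$, with constants depending
on $d$, $R$ and the law of $X_0$.
\end{corollary}

\begin{remark}
Assumption {\bf(A1)} cannot be dropped from Theorem \ref{Th:cap}. Let $d=1$ and
$X_0(t)=\xi\cos t+\eta\sin t$ on $I=[0,\pi]$, with $\xi,\eta$ independent standard
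normal variables. The graph always meets $I\times\{0\}$. But every probability
measure on this set has energy $\iint|\sin(s-t)|^{-1}d\mu\,d\mu=\infty$.
\end{remark}

We recall the facts on second quantization that we need; see
\cite[Chapters 4 and 5]{Janson}. Every real separable Hilbert space $\cK$ can be
realized as a Gaussian space. Let $L^p(\cK)$ be the $L^p$ space of the
$\sigma$-field it generates, and identify the $n$-th Wiener chaos isometrically
with the symmetric tensors in $\cK^{\otimes n}$. For a contraction
$A:\cK\to\cK'$, let $\Gamma(A)$ act as $A^{\otimes n}$ on the $n$-th chaos. Then:
\begin{itemize}
\item $\Gamma(A)$ is a positivity preserving contraction from $L^p(\cK)$ to
$L^p(\cK')$, and $\Gamma(AB)=\Gamma(A)\Gamma(B)$;
\item $\Gamma(A\oplus\Id)$ acts as $\Gamma(A)$ on the first of two independent
variables;
\item if $A$ is an orthogonal projection, then $\Gamma(A)$ is the conditional
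expectation given its range.
\end{itemize}
By Nelson's hypercontractivity and duality, the $n$-th chaos component $Z_n$ of
$Z\in L^2$ satisfies
\begin{equation}\label{e:hyper}
\|Z_n\|_r\le r^{n/2}\|Z_n\|_2\quad(r\ge2),\qquad
\|Z_n\|_2\le(p-1)^{-n/2}\|Z\|_p\quad(1<p\le2).
\end{equation}

Fix $p\in(1,2]$ and a finite set $T$. A \emph{family} $A=(A_t)_{t\in T}$ consists
of contractions between two fixed Hilbert spaces. Sums and products of families
are taken at the same $t$. Let $\fm(A)\ge1$ be the best constant in
\[
\Big\|\max_{t\in T}|\Gamma(A_t)Z|\Big\|_p\le\fm(A)\|Z\|_p .
\]
By density it is enough to test $Z\in L^2$. A family that does not depend on $t$
has $\fm=1$.

\begin{lemma}\label{Lem:rules}
For families acting between the appropriate spaces:
\begin{itemize}
\item[(i)] $\fm(AB)\le\fm(A)\fm(B)$ and $\fm(A\oplus B)\le\fm(A)\fm(B)$;
\item[(ii)] $\fm(\sum_i\lambda_iA^{(i)})\le\prod_i\fm(A^{(i)})$ for any finite or
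infinite sequence $\lambda_i\ge0$ with $\sum_i\lambda_i\le1$;
\item[(iii)] the operators
$D=\frac{\Id+A}2B\frac{\Id+A}2-\frac{\Id-A}2B'\frac{\Id-A}2$ form a family, and
$\fm(D)\le\fm(A)^2\fm(B)\fm(B')$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By positivity, $|\Gamma(A_tB_t)Z|\le\Gamma(A_t)\max_s|\Gamma(B_s)Z|$. Next,
$A\oplus B=(A\oplus\Id)(\Id\oplus B)$, and $\fm(A\oplus\Id)\le\fm(A)$ by Fubini's
theorem.

(ii) A finite sum equals $V^*(\bigoplus_iA^{(i)})V$, where
$Vh=(\sqrt{\lambda_i}\,h)_i$ is a contraction. So (i) applies. For an infinite
sum the partial sums converge in norm, hence their second quantizations converge
strongly on $L^2$. As $T$ is finite, the bound passes to the limit.

(iii) With the orthogonal operator
$O=\frac1{\sqrt2}\left(\begin{smallmatrix}\Id&\Id\\ \Id&-\Id\end{smallmatrix}\right)$,
put
\[
\widetilde A=O(\Id\oplus A)O=\frac12\begin{pmatrix}\Id+A&\Id-A\\ \Id-A&\Id+A\end{pmatrix}.
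\]
Then $D$ is the upper left corner of
$\widetilde A\,(\Id\oplus(-\Id))(B\oplus B')\widetilde A$. Apply (i).
\end{proof}

We say that a family $U$ on $\cK$ has \emph{type} $\kappa\ge1$ if the following
holds. For every Hilbert space $\mathcal L$, unit vector
$h\in\cK\otimes\mathcal L$ and $\e\in(0,1]$, the set
$\{(U_t\otimes\Id)h:t\in T\}$ is a union of at most $(2/\e)^\kappa$ sets of
diameter at most $\e$.

\begin{lemma}\label{Lem:small}
There is an absolute constant $C_0$ with the following property. If $U$ has type
$\kappa$, $\delta>0$ and $\eta:=\delta\sqrt{2\kappa/(p-1)}\le\frac12$, then
$\fm(\delta U)\le1+C_0\eta$.
\end{lemma}

\begin{proof}
Put $r=2\kappa$. Let $n\ge1$ and let $Z_n$ be a unit vector of the $n$-th chaos,
with symmetric tensor $h\in\cK\otimes\cK^{\otimes(n-1)}$. Put
$Y_t=\Gamma(U_t)Z_n$ and $h_t=(U_t\otimes\Id)h$. Replacing one factor at a time
and using the symmetry of $h$, we get
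$\|(U_t^{\otimes n}-U_s^{\otimes n})h\|\le n\|h_t-h_s\|$. By \eqref{e:hyper},
\[
\|Y_t\|_r\le r^{n/2},\qquad\|Y_t-Y_s\|_r\le nr^{n/2}\|h_t-h_s\|.
\]
For $i\ge0$ choose a $2^{-i}$-net $T_i\subset T$ for the distance $\|h_t-h_s\|$,
with at most $2^{(i+1)\kappa}$ points. Link each point of $T_i$ to a nearest
point of $T_{i-1}$. Since $T$ is finite, each $Y_t$ is the sum of some $Y_s$ with
$s\in T_0$ and of increments along at most one link of each level. The $L^r$ norm
of a maximum of $k$ variables is at most $k^{1/r}$ times the largest of their
norms. Hence
\[
\Big\|\max_t|Y_t|\Big\|_r\le nr^{n/2}\Big(\sqrt2+\sum_{i\ge1}2^{(i+1)/2}\,2^{1-i}\Big)
\le Cnr^{n/2}.
\]
For general $Z\in L^2$ we have
$\Gamma(\delta U_t)Z=\E Z+\sum_{n\ge1}\delta^n\Gamma(U_t)Z_n$. The second
inequality in \eqref{e:hyper} now gives
$\fm(\delta U)\le1+C\sum_{n\ge1}n\eta^n\le1+4C\eta$.
\end{proof}

Now let $(\cH_t)_{t\in T}$ be $(J,\Lambda)$-transversal. Let $\Pi_t$ and
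$\Pi^j_t$ be the orthogonal projections of $\cH$ onto $\cH_t$ and $\cH_t^j$, and
put
\[
S_t=\frac1J\sum_{j=1}^J\Pi^j_t,\qquad
\theta=\max\Big\{\frac12,\ 1-\frac1{J\Lambda}\Big\}.
\]
Condition \eqref{e:trans} reads $\Id-\Pi_t\le J\Lambda(\Id-S_t)$. Therefore
\begin{equation}\label{e:gap}
S_t=\Id\ \text{ on }\cH_t,\qquad 0\le S_t\le\theta\ \text{ on }\cH_t^\perp.
\end{equation}

\begin{lemma}\label{Lem:type}
For $l\ge1$, the operators $U^{(l)}_t=\theta^{-l}(\Id-S_t)S_t^l$ form a family of
type $4J(l+1)^2$.
\end{lemma}

\begin{proof}
They are contractions by \eqref{e:gap}. We omit the factor $\otimes\,\Id$ from
the notation. Let $\|g\|\le1$ and $\delta\in(0,1]$. For fixed $j$ the projections
are nested, so
$\|\Pi^j_tg-\Pi^j_sg\|^2=\big|\|\Pi^j_tg\|^2-\|\Pi^j_sg\|^2\big|$. Classify $t$
by the integer parts of the $J$ numbers $\|\Pi^j_tg\|^2/\delta^2$. This shows
that each of the sets $\{S_tg\}_t$ and $\{(\Id-S_t)g\}_t$ has a $\delta$-net of
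at most $(2/\delta^2)^J$ vectors of norm at most $1$.

If $\|S_t^ih-g\|\le i\delta$, then $\|S_t^{i+1}h-S_tg\|\le i\delta$, and the same
holds with $\Id-S_t$ as the last factor. By induction, the set
$\{(\Id-S_t)S_t^lh\}_t$ is covered by $(2/\delta^2)^{J(l+1)}$ balls of radius
$(l+1)\delta$. Take $\delta=\e\theta^l/(2l+2)$. As $\theta\ge\frac12$ and
$l+1\le2^l$, we have $2/\delta^2\le2^{4l+3}\e^{-2}\le(2/\e)^{4(l+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:max}]
We may assume that $T$ is finite and $Z\in L^p(\cH)$. We may also assume
$p\le2$: for $p>2$, use Jensen's inequality and the case $p=2$ for $|Z|^{p/2}$.
So we must bound $\fm(\Pi)$.

Let $b_i=2i^2+2i+1$, so that $\sum_{i\ge0}b_ix^i=(1+x)^2/(1-x)^3$ for $|x|<1$.
Choose $k=k(p,J,\Lambda)\ge1$ so large that
\[
\sum_{l\ge k}b_{l-k}\,\theta^{l/2}\le1,\qquad
\sum_{l\ge k}\theta^{l/2}\sqrt{\frac{8J(l+1)^2}{p-1}}\le\frac12,
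\]
and define
\[
B_t=\sum_{l\ge k}b_{l-k}(\Id-S_t)S_t^l
=\sum_{l\ge k}\big(b_{l-k}\theta^{l/2}\big)\,\theta^{l/2}U^{(l)}_t .
\]
Lemmas \ref{Lem:rules}(ii), \ref{Lem:small} and \ref{Lem:type} give
$\fm(B)\le e^{C_0/2}$. We have $B_t=g(S_t)$, where $g(1)=0$ and
$g(x)=x^k(1+x)^2/(1-x)^2$ on $[0,\theta]$. The function
$\frac14(1+x)^2x^k-\frac14(1-x)^2g(x)$ equals $1$ at $x=1$ and vanishes on
$[0,\theta]$. By \eqref{e:gap} and the spectral theorem,
\begin{equation}\label{e:identity}
\Pi_t=\frac{\Id+S_t}2\,S_t^k\,\frac{\Id+S_t}2-\frac{\Id-S_t}2\,B_t\,\frac{\Id-S_t}2 .
\end{equation}
Doob's inequality gives $\fm(\Pi^j)\le p/(p-1)$ for each $j$. Hence
$\fm(S)\le(p/(p-1))^J$ by Lemma \ref{Lem:rules}(ii). Applying Lemma
\ref{Lem:rules}(iii) to \eqref{e:identity}, we conclude that
\[
\fm(\Pi)\le e^{C_0/2}\Big(\frac p{p-1}\Big)^{J(k+2)}.\qedhere
\]
\end{proof}

Taking $d$ independent copies replaces every projection by a direct sum of $d$
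copies of itself. This preserves \eqref{e:trans} with the same $J$ and $\Lambda$.
So under {\bf(A1)} there is a constant $C_1$, independent of $d$, with the
following property. If $\tau$ is a random point of $I$ taking finitely many
values and $\phi,Z\ge0$ are random variables, then
\begin{equation}\label{e:tau}
\sum_t\E\big[\phi\,\1_{\{\tau=t\}}\,\E[Z\,|\,X(t)]\big]\le C_1\|\phi\|_2\|Z\|_2 .
\end{equation}
No stopping time property is required of $\tau$.

\begin{proof}[Proof of Theorem \ref{Th:cap}]
Write $\Omega_G$ for the event that the graph of $\bar X$ meets $G$. For a finite
measure $\mu$, put $Z=\int\Phi^m_r(x,\bar X(s))\,\mu(ds,dx)$. The semigroup
property of the Mehler kernel gives
\begin{equation}\label{e:Z}
\E[Z\,|\,\bar X(t)=y]=\int\Phi^m_{r\rho(s,t)}(x,y)\,\mu(ds,dx),\qquad
\E Z^2=\iint\Phi^m_{r^2\rho}\,d\mu\,d\mu\le\cE(\mu).
\end{equation}

\emph{Lower bound.} Let $\mu$ be a probability measure carried by $G$. Let
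$K\subset G$ be compact and $U\supset K$ open. Then
\[
\sqrt{\cE(\mu)\bP(\Omega_U)}\ge\E[Z\1_{\Omega_U}]
\ge\int\mu(ds,dx)\int\1_U(s,y)\Phi^m_r(x,y)\,\gamma(dy).
\]
As $r\to1$ and $m\to d$, the measure $\Phi^m_r(x,y)\gamma(dy)$ converges weakly to
$\delta_x$. By Fatou's lemma, $\bP(\Omega_U)\ge\mu(K)^2/\cE(\mu)$. Let $U$ shrink
to $K$, using the compactness of the graph. Then let $\mu(K)\to1$.

\emph{Upper bound.} Let $\Omega_0$ be an event and $\tau$ a random point of $I$.
We claim that the measure
$\mu=\bP(\Omega_0\cap\{(\tau,\bar X(\tau))\in\cdot\,\})$ satisfies
\begin{equation}\label{e:energy}
\cE(\mu)\le C_1^2\,\bP(\Omega_0).
\end{equation}
Suppose first that $\tau$ takes values in a finite set $T$. Then
$\mu\le\sum_{t\in T}\delta_t\otimes\gamma$, so $\cE(\mu)\le|T|^2<\infty$. By
\eqref{e:Z} and \eqref{e:tau} with $\phi=\1_{\Omega_0}$,
\[
\iint\Phi^m_{r\rho}\,d\mu\,d\mu\le C_1\sqrt{\bP(\Omega_0)\cE(\mu)}.
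\]
Taking the supremum over $m$ and $r$ gives \eqref{e:energy}. A general $\tau$ is
a limit of finitely valued ones, and the corresponding measures converge weakly.
The kernels are continuous and nonnegative, so $\cE$ is lower semicontinuous.
This proves the claim.

By the measurable section theorem \cite[III.44]{DM}, $\Omega_G$ is measurable and
there is a random point $\tau$ with $(\tau,\bar X(\tau))\in G$ on $\Omega_G$. If
$\bP(\Omega_G)>0$, take $\Omega_0=\Omega_G$. Then $\mu/\bP(\Omega_G)$ is a
probability measure carried by $G$, with energy at most $C_1^2/\bP(\Omega_G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Q}]
After dividing $I$ into finitely many intervals, we may assume $\rho\ge\frac12$.
Put $\ell(s,t)=-\log\rho(s,t)$. By {\bf(A2)},
$\ell\asymp1-\rho\asymp\Delta^2$. A $\Delta$-ball in $I$ of radius $r$ has
Lebesgue measure comparable to $\min\{r,1\}^Q$. Since $e_\nu$ is nonincreasing,
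it follows that
\begin{equation}\label{e:int}
\int_Ie_\nu(\ell(s,t))\,ds\le C\cE_Q(\nu),\qquad t\in I.
\end{equation}
Hence the product of $\nu$ and the uniform distribution on $I$ has energy at most
$C\cE_Q(\nu)$. Theorem \ref{Th:cap} now gives the lower bound in (i).

Let $\tau$ take finitely many values, let $\phi\ge0$ be bounded, and put
$\nu=\E[\phi\,\1_{\{\bar X(\tau)\in\cdot\}}]$. We shall prove
\begin{equation}\label{e:EQ}
\cE_Q(\nu)\le C\|\phi\|_2^2 .
\end{equation}
We have $\nu=h\gamma$ with $h\ge0$ bounded, so $\cE_Q(\nu)<\infty$. Let
$Z=\int_Ih(\bar X(s))\,ds$. Then $\E Z^2\le C\cE_Q(\nu)$ by \eqref{e:int}, and
\[
\E[Z\,|\,X(t)]=V_t(\bar X(t)),\qquad V_t=\int_IP_{\ell(s,t)}h\,ds .
\]

Choose $u_0>0$ such that $\max_s\ell(s,t)\ge2u_0$ for all $t$. Fix $t\in I$ and
$\e\in(0,1)$. For $u\le u_0$ let $I_u=\{s\in I:u\le\ell(s,t)\le(1+\e)u\}$. By
continuity there is $s^*$ with $\ell(s^*,t)=(1+\e/2)u$. Since $\sqrt{1-\rho}$
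satisfies the triangle inequality,
\[
|\ell(s,t)-\ell(s^*,t)|\le2|\rho(s,t)-\rho(s^*,t)|
\le C\Delta(s,s^*)\big(\sqrt u+\Delta(s,s^*)\big).
\]
So $I_u$ contains the $\Delta$-ball in $I$ with center $s^*$ and radius
$c\e\sqrt u$, and $|I_u|\ge c_\e u^{Q/2}$. For $s\in I_u$ we have, $\gamma$-almost
everywhere,
\[
P_uh\le P_{\ell(s,t)}h+\int_u^{(1+\e)u}|LP_vh|\,dv .
\]
Average over $s\in I_u$, multiply by $u^{Q/2-1}$ and integrate in $u$. Because
$\int_{v/(1+\e)}^vdu/u\le\e$, we obtain
\[
\int_0^{u_0}u^{Q/2-1}P_uh\,du\le C_\e V_t+\e\int_0^{2u_0}v^{Q/2}|LP_vh|\,dv .
\]
Evaluate at $\bar X(t)$, multiply by $\phi\1_{\{\tau=t\}}$, sum over $t$ and take
expectations. By \eqref{e:tau}, the quantity
$W=\int_0^{u_0}u^{Q/2-1}e_\nu(u)\,du$ satisfies
\begin{equation}\label{e:W}
W\le C_\e C_1\|\phi\|_2\|Z\|_2+\e\int_0^{2u_0}v^{Q/2}\langle|LP_vh|,h\rangle\,dv .
\end{equation}
The positivity and symmetry of $P_{v/2}$, and the spectral theorem, give
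\[
\langle|LP_vh|,h\rangle\le\langle|LP_{v/2}h|,P_{v/2}h\rangle
\le\frac4v\|P_{v/4}h\|_2^2=\frac4v\,e_\nu(v/2).
\]
So the last term of \eqref{e:W} is at most $2^{Q/2+2}\e W$, and we absorb it by
taking $\e=2^{-Q/2-3}$. Since $e_\nu$ is nonincreasing,
$\cE_Q(\nu)\le CW\le C\|\phi\|_2\,\cE_Q(\nu)^{1/2}$. This is \eqref{e:EQ}.

The functional $\cE_Q$ is lower semicontinuous. So the upper bound in (i) follows
from \eqref{e:EQ} by approximation and measurable section, exactly as in the
previous proof. For (ii), let $T$ be finite and let $\tau$ maximize
$|f(\bar X(t))|$ on $T$. Put $g=(1-L)^{Q/4}f$. As $(1-L)^{-Q/4}$ preserves
positivity,
\[
\E\big[\phi\,|f(\bar X(\tau))|\big]=\langle|f|,h\rangle
\le\langle|g|,(1-L)^{-Q/4}h\rangle\le C\|g\|_2\|\phi\|_2 .
\]
Take the supremum over $\phi$, and then let $T$ increase.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co:Riesz}]
The lower bound is \cite[Theorem 2.1]{BLX}. Given $X(t)=x$, the vector $X(s)$ is
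Gaussian with mean $(1+O(\Delta))x$ and independent components of variance
$\asymp\Delta^2$, where $\Delta=\Delta(s,t)$. For $|x|,|y|\le R+1$, its density at
$y$ therefore lies between $c\Delta^{-d}e^{-C|x-y|^2/\Delta^2}$ and
$C\Delta^{-d}e^{-c|x-y|^2/\Delta^2}$. The integral of either bound over $s\in I$
is comparable to $K_{d-Q}(|x-y|)$.

Let $\tau$ take finitely many values, and let $\Omega_0$ be an event on which
$|X(\tau)|\le R+1$. The law of $X(\tau)$ on $\Omega_0$ has a bounded Lebesgue
density $h$, and hence a finite $K_{d-Q}$-energy $W$. Put $Z=\int_Ih(X(s))\,ds$.
Then
\[
\E[Z\,|\,X(t)=x]\asymp\int K_{d-Q}(|x-y|)h(y)\,dy,\qquad|x|\le R+1 .
\]
Thus $\E Z^2=\int_I\E[h(X(t))Z]\,dt\le CW$, and \eqref{e:tau} gives
$W\le C\sqrt{\bP(\Omega_0)W}$. So $W\le C\bP(\Omega_0)$.

Now let $\tau$ be a random point with $X(\tau)\in F$ on the hitting event. Apply
the last bound to finitely valued $\tau_i\to\tau$ and to the part of the hitting
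event where $|X(\tau_i)|\le R+1$. Lower semicontinuity of the energy finishes the
proof.
\end{proof}

\section{Examples of Gaussian random fields}\label{sec:ex}

In all examples we use the $2N$ filtrations generated by coordinate half-spaces.
Let $\cH$ be the closed span of $\{X_0(s):s\in I\}$, and let $\cH_t^{j,\pm}$ be
the closed span of $\{X_0(s):s\in I,\ \pm(s_j-t_j)\ge0\}$. Then {\bf(A1)} follows
from
\begin{equation}\label{e:half}
\Var(Y\,|\,X_0(t))\le\Lambda\sum_{j,\pm}\Var(Y\,|\,\cH^{j,\pm}_t),
\qquad Y\in\cH,\ t\in I .
\end{equation}
Unlike the Markov property, \eqref{e:half} survives if the variances of all
linear combinations $\sum_ia_iX_0(s_i)$ are changed by factors bounded above and
below.

\subsection{Processes with stationary increments}\label{ss:one}
Let $N=1$, $I\subset(0,\infty)$ and $X_0(0)=0$. Suppose that
$\E(\int y\,dX_0)^2=\int|\hat y(\xi)|^2v(\xi)\,d\xi$ for step functions $y$, where
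$v$ is a Muckenhoupt $A_2$ weight. Fractional Brownian motion is the case
$v=c|\xi|^{1-2H}$, $0<H<1$.

The Hilbert transform is bounded on $L^2(v)$ \cite{HMW}. Hence the map
$y\mapsto y\1_{(-\infty,t]}$, that is, $R_tX_0(s)=X_0(s\wedge t)$, extends to an
operator on $\cH$ whose norm is bounded uniformly in $t$. Let $Y^\pm$ be the
projections of $Y$ onto $\cH_t^{1,\pm}$. Then $R_tY^-=Y^-$ and
$R_tY^+\in\R X_0(t)$, and
\[
Y-R_tY^+=(\Id-R_t)(Y-Y^-)+R_t(Y-Y^+).
\]
Taking norms proves \eqref{e:half}.

\subsection{Fractional Brownian sheets}\label{ss:sheet}
Let $X_0$ be a fractional Brownian sheet with indices $H_1,\dots,H_N\in(0,1)$,
and let $I\subset(0,\infty)^N$. Then $\cH$ is the tensor product of the spaces of
$N$ one-parameter fractional Brownian motions $B_j$, and
$X_0(t)=B_1(t_1)\otimes\dots\otimes B_N(t_N)$. Let $\pi_j$ project the $j$-th
factor onto $\R B_j(t_j)$. These projections commute, so
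$\Id-\pi_1\cdots\pi_N\le\sum_j(\Id-\pi_j)$. Applying Section \ref{ss:one} in each
factor gives \eqref{e:half}. Assumption {\bf(A2)} is well known here
\cite{BLX,Xiao09}, and $Q=\sum_j1/H_j$.

\subsection{Fields with a Sobolev Cameron--Martin space}
The Cameron--Martin space of $X_0$ consists of the functions $f(s)=\E[YX_0(s)]$
on $I$, $Y\in\cH$, with the norm $\|Y\|_2$. Fix $H_1,\dots,H_N\in(0,1)$, of which
the last $m\ge1$ are equal. Let $\xi'$ denote the last $m$ coordinates of
$\xi\in\R^N$. For $0\le b<m$ put
\begin{gather*}
w(\xi)=1+\sum_j|\xi_j|^{H_j},\qquad a=1+\tfrac12(Q-b/H_N),\\
\|f\|_{(b)}^2=\int|\hat f|^2|\xi'|^b\,d\xi,\qquad
\|f\|_\bS^2=\int|\hat f|^2|\xi'|^bw^{2a}\,d\xi .
\end{gather*}
Let $\bS$ be the space of real functions on $\R^N$ with integrable Fourier
transform and $\|f\|_\bS<\infty$. It is a Hilbert space, since
$|\xi'|^{-b}w^{-2a}$ is integrable.

\begin{proposition}\label{Prop:Sob}
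Suppose that the Cameron--Martin space of $X_0$ is the space of restrictions to
$I$ of functions in $\bS$, with a norm equivalent to the quotient norm. Then
\eqref{e:half} and {\bf(A2)} hold.
\end{proposition}

\begin{proof}
\emph{Step 1: dyadic estimates.} For a multi-index $\alpha$ put
$[\alpha]=\sum_j\alpha_j/H_j$. Write $f\in\bS$ as $\sum_{k\ge0}f_k$, where
$\hat f_k$ is the restriction of $\hat f$ to $\{2^k\le w<2^{k+1}\}$, and put
$c_k=\|f_k\|_\bS$. The integral of $|\xi'|^{-b}$ over this shell is at most
$C4^{k(a-1)}$. With the Cauchy--Schwarz inequality we get
\begin{equation}\label{e:LP}
\|\partial^\alpha f_k\|_{(b)}\le C_\alpha2^{k([\alpha]-a)}c_k,\qquad
\|\partial^\alpha f_k\|_\infty\le C_\alpha2^{k([\alpha]-1)}c_k .
\end{equation}
Conversely, suppose that functions $g_k$ satisfy
\begin{equation}\label{e:synth}
\|\partial^\alpha g_k\|_{(b)}\le C_\alpha2^{k([\alpha]-a)}\tilde c_k
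\qquad\text{for all }\alpha .
\end{equation}
Then the part of $g_k$ in the $l$-th shell has $\bS$-norm at most
$C2^{-|k-l|}\tilde c_k$. Hence $\|\sum_kg_k\|_\bS\le C\|\tilde c\|_{\ell^2}$.

\emph{Step 2: conical cutoffs.} Call $\chi$ a \emph{symbol} if it is smooth off
the origin and $|\partial^\alpha\chi(s)|\le C_\alpha\Delta(s,0)^{-[\alpha]}$ for
all $\alpha$. A symbol satisfies Mikhlin's conditions in the last $m$ variables,
uniformly in the others. Mikhlin multipliers are bounded on $L^2(v)$ for every
$A_2$ weight $v$ \cite{KW}, and $|\xi'|^b\in A_2(\R^m)$. So multiplication by a
symbol is bounded for $\|\cdot\|_{(b)}$. (For $b=0$ this is trivial.) We claim
the Hardy-type inequality
\begin{equation}\label{e:Hardy}
\|\chi f\|_\bS\le C\|f\|_\bS\qquad\text{if }f\in\bS\text{ and }f(0)=0 .
\end{equation}
Let $\varphi\in C_c^\infty$ equal $1$ near $0$. Put
$\varphi_k(s)=\varphi(2^{k/H_1}s_1,\dots,2^{k/H_N}s_N)$ and $F_k=\sum_{l\le k}f_l$.
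Off the origin,
\[
\chi f=\sum_k\chi(1-\varphi_k)f_k+\sum_k\chi(\varphi_k-\varphi_{k+1})F_k .
\]
The functions $2^{-k[\alpha]}\partial^\alpha(\chi(1-\varphi_k))$ are symbols,
uniformly in $k$. By Leibniz's rule and \eqref{e:LP}, the terms of the first sum
satisfy \eqref{e:synth} with $\tilde c_k=c_k$.

For the second sum, let $\delta=\min\{1,\min_j1/H_j-1\}>0$ and
$\tilde c_k=\sum_l2^{-\delta|k-l|}c_l$. On the support of
$\varphi_k-\varphi_{k+1}$ we have
\[
|\partial^\alpha F_k|\le C_\alpha2^{k([\alpha]-1)}\tilde c_k .
\]
For $\alpha\ne0$ this holds everywhere, by \eqref{e:LP}. For $\alpha=0$ it follows
from $F_k(0)=-\sum_{l>k}f_l(0)$, \eqref{e:LP} and the mean value theorem. So the
$k$-th term is $2^{-k}\tilde c_k$ times the dilate, as in $\varphi_k$, of a
function from a fixed bounded subset of $C_c^\infty$. Scaling gives
\eqref{e:synth}. This proves \eqref{e:Hardy}.

\emph{Step 3: proof of \eqref{e:half}.} Take a smooth partition of unity on the
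unit sphere subordinate to the sets $\{\pm s_j<0\}$. Extend it so that it is
invariant under the dilations $s\mapsto(r^{1/H_j}s_j)_j$. This gives symbols
$\chi_{j,\pm}$ that sum to $1$ and vanish on $\{\pm s_j\ge0\}$.

Both sides of \eqref{e:half} are unchanged if a multiple of $X_0(t)$ is added to
$Y$. So we may assume that $f=\E[YX_0(\cdot)]$ vanishes at $t$. Extend $f$ to
$\R^N$ with $\|f\|_\bS\le C\|Y\|_2$. By \eqref{e:Hardy}, the functions
$\chi_{j,\pm}(\cdot-t)f$ correspond to variables $Y_{j,\pm}\in\cH$ with
\[
\sum Y_{j,\pm}=Y,\qquad\|Y_{j,\pm}\|_2\le C\|Y\|_2,\qquad Y_{j,\pm}\perp\cH^{j,\pm}_t .
\]
Hence $\|Y\|_2^2=\sum\E[YY_{j,\pm}]\le C\|Y\|_2\sum\Var(Y\,|\,\cH^{j,\pm}_t)^{1/2}$,
which gives \eqref{e:half}.

\emph{Step 4: proof of {\bf(A2)}.} Summing \eqref{e:LP} over $k$ gives
$|f(s)-f(t)|\le C\Delta(s,t)\|f\|_\bS$. This is the upper bound. For $s\neq t$,
choose $k$ with $2^{-k}\asymp\Delta(s,t)$ such that $f=\varphi_k(\cdot-s)$ vanishes
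at $t$. Then $f(s)=1$ and $\|f\|_\bS\le C2^k$, so
$1\le C2^k\Var(X_0(s)\,|\,X_0(t))^{1/2}$.
\end{proof}

\subsection{Multiparameter fractional Brownian motions}
Let $0\notin I$. Let $X_0$ have stationary increments, $X_0(0)=0$, and a spectral
density $\mathsf f(\xi)\asymp(\sum_j|\xi_j|^{H_j})^{-Q-2}$. Multiparameter
fractional Brownian motion is an example, with $H_j=H$ and $Q=N/H$. We check the
hypothesis of Proposition \ref{Prop:Sob} with $b=0$.

The Cameron--Martin functions are $f(s)=\int(e^{is\cdot\xi}-1)g(\xi)\,d\xi$, and
the squared norm of $f$ is the least possible value of $\int|g|^2/\mathsf f$. The
function $\int_{|\xi|>1}e^{is\cdot\xi}g\,d\xi$ lies in $\bS$. The rest of $f$ is
smooth, with derivatives locally bounded by a constant times the norm. So it lies
in $\bS$ after multiplication by a cutoff equal to $1$ on $I$. Conversely, let
$f\in\bS$, and fix $\eta\in C_c^\infty(\R^N\setminus I)$ with $\eta(0)=1$. Then
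$f-f(0)\eta$ vanishes at $0$ and agrees with $f$ on $I$. Its Fourier transform
provides $g$, because $1/\mathsf f\le Cw^{Q+2}$.

\subsection{Systems of linear stochastic heat equations}
Let $X_0$ solve $\partial_tu=\Delta_xu+\dot M$ on $\R_+\times\R^m$ with
$u(0,\cdot)=0$. The noise is white in time and has spatial covariance
$|x-y|^{-\beta}$, where $0<\beta<2\wedge m$. We also allow space-time white noise
when $m=1$, and then set $\beta=1$. Let $I\subset(0,t_0)\times\R^m$. Take
\[
N=1+m,\qquad H_1=\frac{2-\beta}4,\qquad H_2=\dots=H_N=\frac{2-\beta}2,\qquad b=m-\beta .
\]
Then $Q=(4+2m)/(2-\beta)$ and $w^{2a}\asymp1+\xi_1^2+|\xi'|^4$. Thus
$\|f\|_\bS\asymp\|(\partial_t+1-\Delta_x)f\|_{(b)}$.

The Cameron--Martin functions are the solutions of $(\partial_t-\Delta_x)f=g$,
$f(0,\cdot)=0$, with norm a constant times the least value of $\|g\|_{(b)}$.
Duhamel's formula gives $\|f\1_{\{0<t<t_0\}}\|_{(b)}\le t_0\|g\|_{(b)}$. Let
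$\eta\in C_c^\infty(0,t_0)$ equal $1$ on the time range of $I$. Since
$(\partial_t-\Delta_x)(\eta f)=\eta(\partial_t-\Delta_x)f+\eta'f$, multiplication
by $\eta$ maps each of the two spaces boundedly into the other. So Proposition
\ref{Prop:Sob} applies.

\begin{remark}
Our assumptions are not those of \cite{LSXY}. We make no claim here about the
wave equations and the variable coefficient heat equations treated there.
\end{remark}

\section{Collision of eigenvalues of large random matrices}\label{sec:rm}

Let $\mathbb M$ be the space of real symmetric ($\beta=1$) or complex Hermitian
($\beta=2$) $n\times n$ matrices, with the Hilbert--Schmidt norm $|\cdot|$.
Identify it isometrically with $\R^d$, so that $X$ becomes a matrix-valued field.
Then $\sqrt2X$ is the field $X^\beta$ of \cite{JN,SXY,LSXY}, and $\gamma$ is the
law of the GOE or GUE. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of
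$M\in\mathbb M$. For fixed $k\ge2$ put
\[
g_k(M)=\min_i(\lambda_{i+k-1}-\lambda_i),\qquad q=k-1+\beta\frac{k(k-1)}2 .
\]
Thus $q=(k+2)(k-1)/2$ for $\beta=1$, and $q=k^2-1$ for $\beta=2$.

\begin{theorem}\label{Th:matrix}
Assume {\bf(A1)} and {\bf(A2)}. For all $n\ge k$ and $0<\e\le1$,
\[
\bP\Big(\min_{t\in I}g_k(X(t))\le\e\Big)\asymp
\begin{cases}
\min\{1,\ n^{1+q/2}\e^{q-Q}\},&Q<q,\\
\min\{1,\ n^{1+q/2}/\log(e/\e)\},&Q=q,\\
1,&Q>q.
\end{cases}
\]
The constants depend only on $k$ and the law of $X_0$.
\end{theorem}

Letting $\e\to0$, we see that $k$ eigenvalues collide with positive probability
exactly when $Q>q$, and that this probability is then bounded below uniformly in
$n$. In the critical case the closest approach is exponentially small:
\[
\bP\Big(\min_{t\in I}g_k(X(t))\le\exp(-x\,n^{1+q/2})\Big)\asymp\frac1x,\qquad x\ge1 .
\]
By contrast, the smallest gap of a single GUE or GOE matrix is polynomially small
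\cite{BB,FTW}.

We first introduce coordinates near the degenerate matrices. Fix a \emph{block}
of indices $\{i,\dots,i+k-1\}$, and let $x$ be the mean of its eigenvalues. Put
$b_a=\lambda_a-x$ for $a$ in the block, $y_j=\lambda_j-x$ for $j$ outside it, and
\[
w_i=\Big(\sum_ab_a^2\Big)^{1/2},\qquad D_i=\sum_jy_j^{-2}.
\]
Then $w_i\asymp\lambda_{i+k-1}-\lambda_i$. If $M$ has simple spectrum, write
$M=M_0+B$, where $M_0$ is obtained by replacing the eigenvalues of the block by
$x$. Let $\Sigma_i$ be the set of all such $M_0$. The matrix $B$ belongs to the
$q$-dimensional space of traceless self-adjoint operators on the $x$-eigenspace
of $M_0$. It is orthogonal to $M_0$, and $|B|=w_i$.

By Weyl's integration formula \cite[Section 4.1]{AGZ}, under Lebesgue measure the
eigenvectors are Haar distributed and the eigenvalues have density
$c\prod_{l<l'}|\lambda_l-\lambda_{l'}|^\beta$. Split this product into pairs inside
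the block, mixed pairs and pairs outside. The first factor, together with the
rotations of the block, gives Lebesgue measure $dB$. Therefore
\begin{equation}\label{e:tube}
dM=\cJ(M_0,B)\,dB\,\varsigma(dM_0),\qquad\cJ=\prod_{j}\prod_a(1-b_a/y_j)_+^\beta .
\end{equation}
The positive parts express the ordering of the eigenvalues. Under the measure
$\varsigma$ on $\Sigma_i$, the variables $(x,(\lambda_j))$ have density
$c'\prod_j|y_j|^{k\beta}\prod_{j<j'}|\lambda_j-\lambda_{j'}|^\beta$, with $c'$
independent of $i$. Since $\sum_ab_a=0$, the inequalities $(1-z)_+\le e^{-z}$, and
$1-z\ge e^{-z-z^2}$ for $|z|\le\frac12$, give
\begin{equation}\label{e:J}
\cJ\le1,\qquad\text{and}\qquad\cJ\ge e^{-1/2}\ \text{ if }|B|^2D_i\le\tfrac14 .
\end{equation}

Let $\Sigma=\bigcup_i\Sigma_i$, and write $D$ for the function equal to $D_i$ on
$\Sigma_i$. Let $\varpi$ be $\varsigma$ multiplied by the density of $\gamma$, and
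put $a_n=\varpi(\Sigma)$. Finally, let
\[
r_0=\frac1{10\sqrt n},\qquad F_r=\{\min_iw_i\le r\},\qquad
\cN_r(M)=\#\{i:w_i\le r,\ D_i\le2n\}.
\]

\begin{lemma}\label{Lem:static}
With constants depending only on $k$, we have $a_n\asymp n^{1+q/2}$, and
$\gamma(F_r)\le Ca_nr^q$ for all $r>0$. For $r\le2r_0$,
\[
\int\cN_r\,d\gamma\asymp a_nr^q,\qquad
\int\cN_r^2\,d\gamma\le C\big(a_nr^q+(a_nr^q)^2\big).
\]
\end{lemma}

\begin{proof}
By \eqref{e:tube} and \eqref{e:J},
\begin{equation}\label{e:first}
\gamma(F_r)\le\sum_i\gamma(w_i\le r)\le Ca_nr^q .
\end{equation}
The sum $\sum_iw_i$ is at most $C\|M\|_{\rm op}$, whose mean is at most $C\sqrt n$.
There are at least $n/k$ blocks. By Markov's inequality, the middle term of
\eqref{e:first} is at least $n/(2k)$ when $r=C'/\sqrt n$ and $C'$ is large. Hence
$a_n\ge cn^{1+q/2}$.

Next we show that $D$ has mean at most $n$ under $\varpi/a_n$. Denote this mean
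by $\mathsf E$. With the $\lambda_j$ in random order, $(x,(\lambda_j))$ has on
$\R^{1+n-k}$ the density
\[
f\propto e^{-kx^2/2}\prod_je^{-\lambda_j^2/2}|y_j|^{k\beta}
\prod_{j<j'}|\lambda_j-\lambda_{j'}|^\beta .
\]
As $k\beta\ge2$, the functions $\partial_xf$ and $f/y_j$ are locally Lipschitz, and
they decay rapidly. So $\int\partial_x^2f=0$ and
$\int\sum_j\partial_{\lambda_j}(f/y_j)=0$. With $\zeta=\sum_j1/y_j$, these two
identities read
\[
k\,\mathsf E(x+\beta\zeta)^2=1+\beta\,\mathsf ED,\qquad
\Big(k\beta+\frac\beta2-1\Big)\mathsf ED
=n-k+\frac1{2\beta}\mathsf E\big[(x+\beta\zeta)^2-x^2\big].
\]
Thus $(k\beta+\frac\beta2-1-\frac1{2k})\,\mathsf ED\le n$. The coefficient is at
least $1$, so $\mathsf ED\le n$. Consequently $\Sigma'=\{D\le2n\}$ satisfies
$\varpi(\Sigma')\ge a_n/2$.

For $r\le2r_0$ and Borel sets $V\subset\Sigma_i\cap\Sigma'$, \eqref{e:tube} and
\eqref{e:J} give
\begin{equation}\label{e:V}
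\gamma(M_0\in V,\ w_i\le r)\asymp r^q\varpi(V).
\end{equation}
Hence $\int\cN_r\,d\gamma\asymp a_nr^q$. Since $\cN_{r_0}\le n$, this also gives
$a_n\le Cn^{1+q/2}$.

If the block $i$ is counted by $\cN_r$, its eigenvalues are at distance at least
$(2n)^{-1/2}-r>2r$ from all others. So any other counted block $i'$ is disjoint
from it. For such $i'$, the quantity $w_{i'}$ is a function of $M_0\in\Sigma_i$.
Applying \eqref{e:V} at the radii $r$ and $r_0$, we get
\[
\gamma(w_i\le r,\ D_i\le2n,\ w_{i'}\le r)\le C(r/r_0)^q\,\gamma(w_{i'}\le r).
\]
Sum over $i$ and $i'$, and use \eqref{e:first} and $nr_0^{-q}\asymp a_n$. This
gives the bound on the second moment.
\end{proof}

The next lemma says that the other eigenvalues can only compress a block.

\begin{lemma}\label{Lem:Dyson}
If $G$ has law $\gamma$, then $\E\,w_i(M+\sqrt v\,G)^2\le w_i(M)^2+qv$ for all
$M\in\mathbb M$ and $v\ge0$.
\end{lemma}

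\begin{proof}
By continuity we may assume that $M$ has simple spectrum. The eigenvalues of
Brownian motion in $\mathbb M$ started at $M$ then remain distinct. They satisfy
$d\lambda_a=dW_a+\frac\beta2\sum_{l\ne a}(\lambda_a-\lambda_l)^{-1}dv$, with
independent Brownian motions $W_a$ \cite[Section 4.3]{AGZ}. By It\^o's formula and
$\sum_ab_a=0$, the drift of $w_i^2$ is
\[
q+\beta\sum_j\sum_a\frac{b_a}{b_a-y_j}
=q-\beta\sum_j\sum_a\frac{b_a^2}{y_j(y_j-b_a)}.
\]
This is at most $q$, because $y_j$ and $y_j-b_a$ have the same sign. Localization
and Fatou's lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:matrix}]
We have $\sigma\asymp1$ and $g_k\asymp\min_iw_i$. By Theorem \ref{Th:Q}(i), whose
constants do not depend on $n$, it suffices to prove for $\e\le1$ that
\begin{equation}\label{e:capF}
\frac1{\Cp_Q(F_\e)}\asymp1+\frac{K_{q-Q}(\e)}{a_n}.
\end{equation}
We use the elementary estimate
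$\int_0^\infty u^{Q/2-1}e^{-u}(\e^2+u)^{-q/2}du\asymp K_{q-Q}(\e)$.

Let $\nu$ be any probability measure carried by $F_\e$. Let $M$ have law $\nu$,
let $G$ be independent with law $\gamma$, and put
$M'=e^{-u/2}M+\sqrt{1-e^{-u}}\,G$. The density of $M'$ with respect to $\gamma$ has
squared $L^2$ norm $e_\nu(u)$, so $e_\nu(u)\ge1$. Let $r^2=2(\e^2+qu)$. By Lemma
\ref{Lem:Dyson} and Markov's inequality, $\bP(M'\in F_r)\ge\frac12$. The
Cauchy--Schwarz inequality and Lemma \ref{Lem:static} give
\[
e_\nu(u)\ge\frac1{4\gamma(F_r)}\ge\frac c{a_n(\e^2+u)^{q/2}} .
\]
Integration in $u$ proves the lower bound in \eqref{e:capF}.

For the upper bound, suppose first that $\e\le r_0$. Take
$\nu=\cN_\e\gamma/\int\cN_\e\,d\gamma$. Let $\e\le r\le r_0$, and let $\psi$ be the
Lebesgue transition density of $P_{r^2/2}$ from any starting point. It is a
Gaussian density with variance $1-e^{-r^2}\ge r^2/2$ in each direction. Hence
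\[
\psi(M)\le e\sqrt{\psi(M+B')\psi(M-B')}\le\frac e2\big(\psi(M+B')+\psi(M-B')\big),
\qquad|B'|\le r .
\]
We average this over $B'$ in the $q$-dimensional space attached to $M_0$. By
\eqref{e:tube} and \eqref{e:J},
\begin{align*}
\int\psi\,\cN_\e\,dM&\le\int_{\Sigma'}\int_{|B|\le\e}\psi(M_0+B)\,dB\,d\varsigma\\
&\le C\Big(\frac\e r\Big)^q\int_{\Sigma'}\int_{|B|\le2r}\psi(M_0+B)\,dB\,d\varsigma
\le C\Big(\frac\e r\Big)^q\int\psi\,\cN_{2r}\,dM .
\end{align*}
That is, $P_{r^2/2}\cN_\e\le C(\e/r)^qP_{r^2/2}\cN_{2r}$ pointwise. Taking
$L^2(\gamma)$ norms and using Lemma \ref{Lem:static}, we obtain
\[
e_\nu(r^2)\le\frac C{(a_nr^q)^2}\int\cN_{2r}^2\,d\gamma
\le C\Big(1+\frac1{a_nr^q}\Big),\qquad\e\le r\le r_0 .
\]
For $u<\e^2$ we use $e_\nu(u)\le\|d\nu/d\gamma\|_2^2\le C(1+a_n^{-1}\e^{-q})$. For
$u>r_0^2$ we use $e_\nu(u)\le e_\nu(r_0^2)\le C$, which holds because
$a_nr_0^q\asymp n$. Thus, for all $u>0$,
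\[
e_\nu(u)\le C\Big(1+\frac1{a_n(\e^2+u)^{q/2}}\Big).
\]
Integration proves the upper bound in \eqref{e:capF} for $\e\le r_0$. If $\e>r_0$,
the measure constructed for $r_0$ is carried by $F_\e$ and has $e_\nu\le C$, so the
bound holds in this case too.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.
\bibitem{Bauer} J. Bauer, Multiparameter processes associated with Ornstein--Uhlenbeck semigroups, in \emph{Classical and Modern Potential Theory and Applications}, Kluwer, 1994.
\bibitem{BB} G. Ben Arous and P. Bourgade, Extreme gaps between eigenvalues of random matrices, \emph{Ann. Probab.} 41 (2013).
\bibitem{BPP} I. Benjamini, R. Pemantle and Y. Peres, Martin capacity for Markov chains, \emph{Ann. Probab.} 23 (1995).
\bibitem{BLX} H. Bierm\'e, C. Lacaux and Y. Xiao, Hitting probabilities and the Hausdorff dimension of the inverse images of anisotropic Gaussian random fields, \emph{Bull. Lond. Math. Soc.} 41 (2009).
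\bibitem{Cairoli} R. Cairoli, Une in\'egalit\'e pour martingales \`a indices multiples et ses applications, \emph{S\'eminaire de Probabilit\'es IV}, Lecture Notes in Math. 124, Springer, 1970.
\bibitem{CW} A. M. Childs and N. Wiebe, Hamiltonian simulation using linear combinations of unitary operations, \emph{Quantum Inf. Comput.} 12 (2012).
\bibitem{DMX} R. C. Dalang, C. Mueller and Y. Xiao, Polarity of points for Gaussian random fields, \emph{Ann. Probab.} 45 (2017).
\bibitem{DN} R. C. Dalang and E. Nualart, Potential theory for hyperbolic SPDEs, \emph{Ann. Probab.} 32 (2004).
\bibitem{DM} C. Dellacherie and P.-A. Meyer, \emph{Probabilities and Potential}, North-Holland, 1978.
\bibitem{Dyson} F. J. Dyson, A Brownian-motion model for the eigenvalues of a random matrix, \emph{J. Math. Phys.} 3 (1962).
\bibitem{FTW} R. Feng, G. Tian and D. Wei, Small gaps of GOE, \emph{Geom. Funct. Anal.} 29 (2019).
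\bibitem{FS} P. J. Fitzsimmons and T. S. Salisbury, Capacity and energy for multiparameter Markov processes, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989).
\bibitem{Fukushima} M. Fukushima, Basic properties of Brownian motion and a capacity on the Wiener space, \emph{J. Math. Soc. Japan} 36 (1984).
\bibitem{HLX} Y. Hakiki, C. Y. Lee and Y. Xiao, Polarity of points for Gaussian random fields in critical dimension, arXiv:2604.08129.
\bibitem{HS} F. Hirsch and S. Song, Markov properties of multiparameter processes and capacities, \emph{Probab. Theory Related Fields} 103 (1995).
\bibitem{HMW} R. Hunt, B. Muckenhoupt and R. Wheeden, Weighted norm inequalities for the conjugate function and Hilbert transform, \emph{Trans. Amer. Math. Soc.} 176 (1973).
\bibitem{Janson} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.
\bibitem{JN} A. Jaramillo and D. Nualart, Collision of eigenvalues for matrix-valued processes, \emph{Random Matrices Theory Appl.} 9 (2020).
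\bibitem{Kakutani} S. Kakutani, Two-dimensional Brownian motion and harmonic functions, \emph{Proc. Imp. Acad. Tokyo} 20 (1944).
\bibitem{KS} D. Khoshnevisan and Z. Shi, Brownian sheet and capacity, \emph{Ann. Probab.} 27 (1999).
\bibitem{KW} D. S. Kurtz and R. L. Wheeden, Results on weighted norm inequalities for multipliers, \emph{Trans. Amer. Math. Soc.} 255 (1979).
\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.
\bibitem{LSXY} C. Y. Lee, J. Song, Y. Xiao and W. Yuan, Hitting probabilities of Gaussian random fields and collision of eigenvalues of random matrices, \emph{Trans. Amer. Math. Soc.} 376 (2023); arXiv:2202.03625.
\bibitem{LX} C. Y. Lee and Y. Xiao, Hitting probabilities, thermal capacity, and Hausdorff dimension results for the Brownian sheet, arXiv:2501.14255.
\bibitem{SXY} J. Song, Y. Xiao and W. Yuan, On collision of multiple eigenvalues for matrix-valued Gaussian processes, \emph{J. Math. Anal. Appl.} 502 (2021).
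\bibitem{Sugita} H. Sugita, Positive generalized Wiener functions and potential theory over abstract Wiener spaces, \emph{Osaka J. Math.} 25 (1988).
\bibitem{Talagrand95} M. Talagrand, Hausdorff measure of trajectories of multiparameter fractional Brownian motion, \emph{Ann. Probab.} 23 (1995).
\bibitem{Talagrand98} M. Talagrand, Multiple points of trajectories of multiparameter fractional Brownian motion, \emph{Probab. Theory Related Fields} 112 (1998).
\bibitem{Xiao99} Y. Xiao, Hitting probabilities and polar sets for fractional Brownian motion, \emph{Stochastics Stochastics Rep.} 66 (1999).
\bibitem{Xiao09} Y. Xiao, Sample path properties of anisotropic Gaussian random fields, in \emph{A Minicourse on Stochastic Partial Differential Equations}, Lecture Notes in Math. 1962, Springer, 2009.
\end{thebibliography}

\end{document}
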